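\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\QS}{QS}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tAnn}{\widetilde{\mathrm{Ann}}}
\newcommand{\qAnn}{\mathrm{Ann}_{qs}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
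\newcommand{\D}{\mathbb D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}

\title{Lie theory for the semigroup of annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the semigroup of quasisymmetric annuli, whose two boundary curves may touch, is an Olshanski complexification of the group of quasisymmetric homeomorphisms of the circle. Every integrable path of inward pointing Zygmund vector fields exponentiates to such an annulus, every annulus arises in this way, and every annulus has a unique polar decomposition. We also prove that the Virasoro extension of the semigroup of smooth annuli is universal among smooth central extensions, answering a conjecture of Henriques and Tener.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex vector field $X(\theta)\partial_\theta$ on $S^1$ is \emph{inward pointing} if $\Im X\ge0$. It is \emph{Zygmund} if it is continuous and
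\[
\|X\|_\Lambda:=\|X\|_\infty+\sup_{\theta,\ \eta\neq0}\frac{|X(\theta+\eta)-2X(\theta)+X(\theta-\eta)|}{|\eta|}<\infty .
\]
The real Zygmund fields are exactly the infinitesimal deformations of the identity in the group $\QS$ of quasisymmetric homeomorphisms of $S^1$ \cite{Rei,GL}. We write $\cP$ for the cone of measurable paths $X(t)$, $0\le t\le1$, of inward pointing Zygmund fields that have finite length
\[
\ell(X):=\int_0^1\|X(t)\|_\Lambda\,dt .
\]

Segal and Neretin \cite{Seg,Ner} introduced the semigroup of annuli as a replacement for the complexification of $\Diff(S^1)$, which does not exist as a group. Henriques and Tener \cite{HT24} enlarged it to a semigroup $\Ann$ of smooth annuli whose boundary circles may touch. They constructed a central extension
\[
\C\times\Z\to\tAnn\to\Ann,
\]
and integrated the unitary positive energy representations of the Virasoro algebra to it \cite{HT25}. Their method is to write an annulus as a time-ordered exponential, that is, to sweep it out by curves $h(t)=h(\cdot,t)$ satisfying
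\begin{equation}\label{eq:main}
h_t+Xh_\theta=0 .
\end{equation}
The natural generality for gluing annuli is that of quasisymmetric boundary parametrizations. These give a larger semigroup $\qAnn$, which contains $\QS$. It goes back to Pickrell and to Radnell and Schippers; see \cite{RS}.

We prove three theorems. The first constructs the exponential map of $\qAnn$.

\begin{thmalpha}\label{thm:A}
For every $X\in\cP$, equation \eqref{eq:main} has a unique normalized solution, and this solution consists of nested quasisymmetric curves. The resulting map
\[
\Exp:\cP\to\qAnn
\]
is continuous and holomorphic, and takes concatenation to gluing. The dilatation of $\Exp(X)$ is at most $e^{C\ell(X)}$, where $C$ is an absolute constant.
\end{thmalpha}

A \emph{positive flow} is a one-parameter subgroup of $\QS$ of the form $\tau_s=\varphi^{-1}\circ\exp(sb\partial_\theta)\circ\varphi$, with $\varphi\in\QS$ and $b\ge0$ Lipschitz. Its value at imaginary time is the annulus $\tau_i:=\varphi^{-1}\Exp(ib)\varphi$. We will see that this depends only on the flow.

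\begin{thmalpha}\label{thm:B}
Every $A\in\qAnn$ can be written in exactly one way as $A=\psi\,\tau_i$, with $\psi\in\QS$ and $\tau$ a positive flow. The map $\Exp:\cP\to\qAnn$ is surjective.
\end{thmalpha}

\begin{thmalpha}\label{thm:C}
Let $E\to\Ann$ be a central extension by an abelian Lie group, and suppose that it is smooth over the thick annuli. Then there is a unique homomorphism $\tAnn\to E$ over $\Ann$.
\end{thmalpha}

Theorem~\ref{thm:A} is stated precisely and proven as Theorem~\ref{thm:exp}. Equation \eqref{eq:main} is a Beltrami equation whose coefficient $\mu=-(1+iX)/(1-iX)$ only satisfies $|\mu|\le1$. Equality may hold on sets of positive measure, so the theory of mappings of finite distortion \cite[Ch.~20]{AIM} does not apply. For real $X$ the theorem amounts to Reimann's flow theorem \cite{Rei} combined with conformal welding. When $X\partial_\theta$ extends holomorphically to the disc, \eqref{eq:main} is the Loewner--Kufarev equation.

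The sign condition on $\Im X$ is an instance of condition (P) of Nirenberg and Treves. For smooth coefficients this condition has a classical theory of solvability and integrability \cite{Tre}, \cite[Ch.~26]{Hor}. Local solvability persists for Lipschitz coefficients \cite{Hou} and can fail for H\"older ones \cite{Jac}. Our concern is the critical regularity between these two. Smooth paths, which are the subject of \cite[Conj.~1.4]{HT24}, are treated in passing in Proposition~\ref{prop:smooth}.

Theorem~\ref{thm:B} is proven in Section~\ref{sec:polar}. It is the analogue of Olshanski's decomposition $G\exp(iW)$ of the complex semigroup attached to an invariant cone $W$ in a finite-dimensional Lie algebra \cite{Ols}. For thick annuli it is just uniformization. The new case is that of two quasicircles which meet along an arbitrary closed set.

Theorem~\ref{thm:C} is proven as Theorem~\ref{thm:universal}. Universality was conjectured in \cite[Conj.~1.3]{HT24} and \cite[\S2]{HT25}. We understand it in the Lie-theoretic sense, and make no claim about discontinuous extensions. The closest earlier results are Segal's study of the holomorphic central extensions of his cobordism category \cite{Seg}, and the work of Maibach and Peltola on the second cohomology of analytic deformations of the circle \cite{MP1} and on $\R_+$-extensions of Segal's moduli spaces \cite{MP2}.

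\section{The semigroup of annuli}\label{sec:ann}

Let $\D=\{|z|<1\}$ and $\D^*=\{|z|>1\}$. By a \emph{qc map} we mean an orientation preserving quasiconformal homeomorphism of $\C$. A \emph{quasisymmetric curve} $\gamma$ is the restriction of a qc map to $S^1$. Its bounded and unbounded complementary domains are denoted $\Int\gamma$ and $\Ext\gamma$. We use the measurable Riemann mapping theorem with parameters, along with the following standard facts. For the first two, see \cite{AIM,LV}.

\begin{itemize}
\item[(Q1)] $K$-qc maps are quasisymmetric, with a distortion function that depends only on $K$. Those which send $S^1$ into a fixed bounded set form a normal family, and each limit is constant or $K$-qc.
\item[(Q2)] Quasicircles have zero area. A homeomorphism of $\C$ that is $K$-quasiconformal off a finite union of quasicircles is $K$-qc. Conformal maps $\D\to\Int\gamma$, and conformal maps $\D^*\to\Ext\gamma$, extend to qc maps.
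\item[(Q3)] (Becker \cite{Bec}.) Let $k<1$. A conformal map $f$ of $\D$, or a conformal map $f$ of $\D^*$ fixing $\infty$, with $\big|(1-|z|^2)zf''/f'\big|\le k$ extends to a $\frac{1+k}{1-k}$-qc map.
\item[(Q4)] (S\l odkowski \cite{Slo}.) Let $H(z,s)\in\C$ be injective in $z\in S^1$ and holomorphic in $s$ on the strip $|\Im s|<1$, with $H(z,0)=z$. Then each $H(\cdot,s)$ extends to a qc map, with dilatation bounded locally uniformly in $s$.
\end{itemize}

A pair $(\gamma_0,\gamma_1)$ is \emph{nested} if $\Int\gamma_0\subset\Int\gamma_1$. Its \emph{bulk} is the open set $\Int\gamma_1\cap\Ext\gamma_0$. The pair is \emph{thick} if the two curves are disjoint.

\begin{defn}
$\qAnn$ is the set of nested pairs of quasisymmetric curves, modulo $(\gamma_0,\gamma_1)\sim(\Phi\gamma_0,\Phi\gamma_1)$ for qc maps $\Phi$ that are holomorphic in the bulk. We call such a $\Phi$ an \emph{equivalence}.
\end{defn}

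Let $P_+$ and $P_-$ be the projections onto the Fourier modes $n\ge0$ and $n<0$. A pair $(f,g)$ is in \emph{normal form} if
\[
P_-f=0,\qquad P_+g=e^{i\theta}.
\]
Equivalently, $f$ and $g$ extend to conformal maps $\D\to\Int f$ and $\D^*\to\Ext g$, with $g(z)=z+O(1/z)$. Both curves then lie in $\{|z|\le2\}$, and $\diam g\ge1$.

Every annulus has a unique normal form. For existence, extend $\gamma_j$ to a qc map $\Phi_j$. Solve the Beltrami equation whose coefficient is that of $\Phi_0^{-1}$ on $\Int\gamma_0$, that of $\Phi_1^{-1}$ on $\Ext\gamma_1$, and zero in the bulk. For uniqueness, take an equivalence between normal forms $(f,g)$ and $(\tilde f,\tilde g)$, and redefine it to be $\tilde ff^{-1}$ on $\Int f$ and $\tilde gg^{-1}$ on $\Ext g$. The result is conformal by (Q2), and is therefore the identity.

The product is defined by
\[
(\gamma_1,\gamma_2)\,(\gamma_0,\gamma_1)=(\gamma_0,\gamma_2).
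\]
Representatives with a common middle curve exist by conformal welding. By (Q2), the triple $(\gamma_0,\gamma_1,\gamma_2)$ is unique up to an equivalence of $(\gamma_0,\gamma_2)$. We identify $\varphi\in\QS$ with the annulus $(\varphi,\id)$, so that
\begin{equation}\label{eq:reparam}
\psi\,(\gamma_0,\gamma_1)\,\varphi=(\gamma_0\circ\varphi,\ \gamma_1\circ\psi^{-1}).
\end{equation}

The classes of pairs of smooth embeddings form the semigroup $\Ann$. For these, the normal form and the welding maps are smooth up to the boundary, and they depend smoothly, or holomorphically, on parameters \cite[\S\S2--3]{HT24}.

\begin{defn}
The \emph{dilatation} $K(A)$ is the least $K$ such that the two conformal maps $f$ and $g$ in the normal form of $A$ both extend to $K$-qc maps.
\end{defn}

\begin{lem}\label{lem:K}
Let $\gamma_0,\dots,\gamma_3$ be nested, with $(\gamma_0,\gamma_3)$ in normal form, and let $A_j=(\gamma_{j-1},\gamma_j)$. Put $K=\max(K(A_1),K(A_3))$. Then there is a $K$-qc equivalence from the normal form of $A_2$ to $(\gamma_1,\gamma_2)$. In particular, if $\gamma_1=\gamma_2$, this curve extends to a $K$-qc map. Moreover, $K(AB)\le K(A)K(B)$ for all annuli $A,B$.
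\end{lem}

\begin{proof}
Let $(f_j,g_j)$ be the normal form of $A_j$, and write $(f,g)=(\gamma_0,\gamma_3)$. Take an equivalence from $(f_1,g_1)$ to $(\gamma_0,\gamma_1)$ and redefine it to be $ff_1^{-1}$ on $\Int f_1$. By (Q2) it becomes conformal on $\Int g_1$. Composing it with an extension of $g_1$ gives a $K(A_1)$-quasiconformal map $\alpha:\D\to\Int\gamma_1$ with boundary values $\gamma_1$. In the same way we get a $K(A_3)$-quasiconformal map $\beta:\D^*\to\Ext\gamma_2$ with boundary values $\gamma_2$.

Now take an equivalence $\Phi$ from $(f_2,g_2)$ to $(\gamma_1,\gamma_2)$, and redefine it to be $\alpha f_2^{-1}$ on $\Int f_2$ and $\beta g_2^{-1}$ on $\Ext g_2$. It is then $K$-qc.

If $\gamma_2=\gamma_3$, then $\beta=g$. The composite of $\Phi$ with an extension of $g_2$ is then a $K(A_1)K(A_2)$-qc extension of $g$. The case $\gamma_0=\gamma_1$ gives the corresponding bound for $f$.
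\end{proof}

For $u$ in the Sobolev space $H^{1/2}(S^1)$, set
\[
|u|_\pm^2=\sum_{\pm n>0}|n|\,|\hat u(n)|^2,\qquad Q(u)=|u|_+^2-|u|_-^2=\frac1{2\pi i}\int\bar u\,u_\theta\,d\theta .
\]
Let $\gamma$ extend to a $K$-qc map $\Phi$, let $F$ be a polynomial, and let $u=F\circ\gamma$. By the Dirichlet principle,
\begin{equation}\label{eq:dirichlet}
|u|_+^2+|u|_-^2\le\frac1{2\pi}\int_\D|\nabla(F\circ\Phi)|^2\le\frac K\pi\int_{\Int\gamma}|F'|^2 .
\end{equation}
When $\gamma$ is smooth, the right-hand side equals $KQ(u)$ by Stokes' theorem.

\section{Estimates for elliptic paths}

We call a path $X$ \emph{elliptic} if it is smooth on $S^1\times[0,1]$ and $\Im X>0$. Equation \eqref{eq:main} is then the Cauchy--Riemann equation of a smooth complex structure on the cylinder. By uniformization, it has a solution $h$ which is a diffeomorphism onto a thick annulus in normal form. For $s\le t$, let $h^{s,t}$ be the composite of $h|_{[s,t]}$ with the equivalence that puts $(h(s),h(t))$ in normal form. It again solves \eqref{eq:main}.

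The next estimate does not involve any lower bound for $\Im X$.

\begin{prop}\label{prop:distortion}
There is an absolute constant $C$ such that, for every elliptic path,
\[
\log K\big(h(s),h(t)\big)\le C\int_s^t\|X(r)\|_\Lambda\,dr .
\]
\end{prop}

\begin{proof}
Let $(f_{s,t},g_{s,t})$ be the normal form of $(h(s),h(t))$. It is smooth in $(s,t)$ on the closed set $s\le t$, and equals $(\id,\id)$ when $s=t$. We compute its $t$-derivative $(\dot f,\dot g)$ at $t=s$.

Let $R$ be a Laurent polynomial centred at a point of $\Int h(0)$. Applying Cauchy's theorem to the product of $R$ with the normalizing equivalence gives
\[
\int g_{s,t}\,R(h(t))\,h_\theta(t)\,d\theta=\int f_{s,t}\,R(h(s))\,h_\theta(s)\,d\theta .
\]
We have $\partial_t(R(h)h_\theta)=-\partial_\theta(XR(h)h_\theta)$. Differentiating at $t=s$ therefore yields
\[
\int(\dot g-\dot f+Y)\,R(h(s))\,h_\theta(s)\,d\theta=0,\qquad Y:=ie^{i\theta}X(s).
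\]
The functions $R(h(s))$ are dense in $C(S^1)$, so $\dot f-\dot g=Y$. The normalization forces $\dot f=P_+Y$ and $\dot g=-P_-Y$.

The projections $P_\pm$ are bounded on the Zygmund class, and a holomorphic function $F$ on $\D$ with Zygmund boundary values satisfies $(1-|z|^2)(|F'|+|F''|)\le C\|F\|_\Lambda$ \cite[Chs.~III, VII]{Zyg}. Apply this to $\dot f(z)$ and to $\dot g(1/z)$. For $F=f_{s,s+\varepsilon}$ on $\D$, and for $F=g_{s,s+\varepsilon}$ on $\D^*$, we obtain
\[
\big|(1-|z|^2)zF''/F'\big|\le C\varepsilon\|X(s)\|_\Lambda+O(\varepsilon^2).
\]
The error depends on $X$, but is uniform in $s$ and $z$. By (Q3), $\log K(h(s),h(s+\varepsilon))$ satisfies a bound of the same form. Subdivide $[s,t]$, use the submultiplicativity in Lemma~\ref{lem:K}, and let the mesh tend to zero.
\end{proof}

\section{Time-ordered exponentials of Zygmund vector fields}

Functions in $C^{3/4}(S^1)$ are multipliers of $H^{1/2}$, and by duality of $H^{-1/2}$. Hence
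\begin{equation}\label{eq:mult}
\|Xu_\theta\|_{H^{-1/2}}\le C\|X\|_{C^{3/4}}\|u\|_{H^{1/2}},
\qquad
\|X\|_{C^{3/4}}\le C\|X\|_\infty^{1/4}\|X\|_\Lambda^{3/4},
\end{equation}
where the second inequality is the usual interpolation estimate.

\begin{defn}
Let $X\in\cP$. A \emph{solution} of \eqref{eq:main} is a continuous function $u$ on $S^1\times[0,1]$ such that $\sup_t\|u(t)\|_{H^{1/2}}<\infty$ and
\[
u(t)-u(s)=-\int_s^tX(r)u_\theta(r)\,dr\quad\text{in }H^{-1/2}
\]
for all $s\le t$. It is \emph{normalized} if $P_-u(0)=0$ and $P_+u(1)=e^{i\theta}$.

We write $X_n\to X$ in $\cP$ if $\ell(X_n)$ is bounded and $\int\|X_n-X\|_\infty\,dt\to0$. A family in $\cP$ is \emph{holomorphic} if $\ell$ is locally bounded on it and it is holomorphic with values in $L^1([0,1],C(S^1))$. The same definitions apply on any compact time interval.
\end{defn}

Every $X\in\cP$ is a limit of elliptic paths $X_n$ with $\ell(X_n)\le\ell(X)+1/n$. To construct them, extend $X$ by zero in time, convolve in both variables with a non-negative kernel, and add $i/n$.

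\begin{lem}\label{lem:compact}
Let $X_n\to X$, where the $X_n$ are elliptic and $\ell(X_n)\le L$. Let $h_n$ be the corresponding solutions, and put $K=e^{CL}$. Then a subsequence of $h_n$ converges uniformly to a normalized solution $h$ for $X$. The curves $h(t)$ are nested, they extend to $K$-qc maps, and $K(h(0),h(1))\le K$.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:distortion} and Lemma~\ref{lem:K}, every curve $h_n^{s,t}(r)$ extends to a $K$-qc map. These curves lie in $\{|z|\le2\}$. So they are equicontinuous by (Q1), and bounded in $H^{1/2}$ by \eqref{eq:dirichlet}.

By \eqref{eq:mult}, the $X_n$ converge in $L^1([0,1],C^{3/4})$. The equation then shows that the maps $r\mapsto h_n^{s,t}(r)\in H^{-1/2}$ have a common modulus of continuity. Together with equicontinuity in $\theta$, this makes the $h_n$ equicontinuous on the cylinder. Let $h$ be the uniform limit of a subsequence. Then $h_n(t)\to h(t)$ weakly in $H^{1/2}$ for each $t$, so the equation and the normalization pass to the limit.

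We must rule out that the curves shrink to points. The first Fourier coefficient of $h_n^{s,t}(t)$ is $1$. By the common modulus of continuity, there is a $\delta>0$ such that the first Fourier coefficient of $h_n^{s,t}(s)$ has modulus at least $1/2$ whenever $t-s\le\delta$. In that case the inner curve of $h_n^{s,t}$ has diameter at least $1/2$, while the outer one has diameter at most $4$. Lemma~\ref{lem:K} provides a $K$-qc map that carries this pair to $(h_n(s),h_n(t))$. By quasisymmetry,
\[
\diam h_n(s)\ge c(K)\diam h_n(t),\qquad c(K)>0.
\]
Since $\diam h_n(1)\ge1$, finitely many applications bound $\diam h_n(0)$ from below.

By (Q1), the qc extensions of $h_n(t)$, and those of the conformal maps in the normal form, subconverge to $K$-qc maps. Nestedness is preserved when Jordan curves converge uniformly to Jordan curves.
\end{proof}

We turn to uniqueness. For a smooth solution, the signed area $\pi Q(u(t))$ increases with $t$. To extend this fact we use a commutator argument in the style of DiPerna and Lions \cite{DL}. The Zygmund condition costs a logarithm, which can be absorbed along a subsequence.

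\begin{lem}\label{lem:area}
If $X\in\cP$ and $u$ is a solution, then $Q(u(t))$ is non-decreasing in $t$.
\end{lem}

\begin{proof}
Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$, and supported in $(-2,2)$. Let $S_j$ be the Fourier multiplier $\chi(2^{-j}n)$. Put $\Delta_0=S_0$ and $\Delta_k=S_k-S_{k-1}$. At a fixed time, set
\[
a_k=2^{k/2}\|\Delta_ku\|_{L^2},\qquad c_j=\sum_k2^{-|j-k|/2}a_k .
\]
Then $\sum c_j^2\le C\|u\|_{H^{1/2}}^2$ and $\|\partial_\theta S_ju\|_{L^2}\le C2^{j/2}c_j$. We claim that $r_j:=[X,S_j]u_\theta$ satisfies
\begin{equation}\label{eq:comm}
\|r_j\|_{L^2}\le C\,j\,2^{-j/2}c_j\|X\|_\Lambda\qquad(j\ge1).
\end{equation}

Write $u=S_{j+3}u+\sum_{k\ge j+4}\Delta_ku$. The modulus of continuity of $X$ is at most $C\|X\|_\Lambda\,\eta\log(2+1/\eta)$. Hence $[X,S_j]$ has norm at most $Cj2^{-j}\|X\|_\Lambda$ on $L^2$, which handles the first term. For $k\ge j+4$, comparing frequencies shows that
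\[
[X,S_j]\Delta_ku_\theta=-S_j\big((X-S_{k-3}X)\Delta_ku_\theta\big).
\]
Since $\|X-S_{k-3}X\|_\infty\le C2^{-k}\|X\|_\Lambda$, this term has norm at most $C2^{-k/2}a_k\|X\|_\Lambda$. Summing over $k$ proves \eqref{eq:comm}.

The trigonometric polynomial $u_j=S_ju$ is absolutely continuous in $t$ and satisfies $\partial_tu_j=-X\partial_\theta u_j+r_j$. Therefore
\[
\frac d{dt}Q(u_j)=\frac1\pi\int\Im X\,|\partial_\theta u_j|^2\,d\theta+\frac1\pi\Im\int\bar r_j\,\partial_\theta u_j\,d\theta\ \ge\ -C\,j\,c_j^2\|X\|_\Lambda .
\]
The numbers $e_j=\int_0^1c_j(t)^2\|X(t)\|_\Lambda\,dt$ are summable, so $je_j\to0$ along a subsequence. Integrate from $s$ to $t$ and pass to the limit along that subsequence.
\end{proof}

\begin{lem}\label{lem:unique}
A path $X\in\cP$ has at most one normalized solution.
\end{lem}

\begin{proof}
Let $w$ be the difference of two normalized solutions. Then $Q(w(0))\ge0\ge Q(w(1))$, so $Q(w(t))=0$ for all $t$ by Lemma~\ref{lem:area}.

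Fix $t>0$. Let $k=\lim k_n$ be a normalized solution on $[0,t]$ given by Lemma~\ref{lem:compact}. For a polynomial $F$, the functions $v_n=F\circ k_n$ are solutions for $X_n$, and they are bounded in $H^{1/2}$ by \eqref{eq:dirichlet}. Thus $v=F\circ k$ is a solution for $X$ on $[0,t]$, and $P_-v(0)=0$.

Since $k_n(t)$ is smooth, \eqref{eq:dirichlet} gives
\[
|v_n(t)|_-\le\kappa\,|v_n(t)|_+,\qquad\kappa^2=\frac{K-1}{K+1}<1 .
\]
The polynomials $P_+v_n(t)$ have degree at most $\deg F$, so the right-hand side converges. Hence $|v(t)|_-\le\kappa|v(t)|_+$.

Lemma~\ref{lem:area} also gives $Q((w-v)(t))\ge Q((w-v)(0))\ge0$. At time $t$ we therefore have
\[
|w|_-\le|v|_-+|w-v|_-\le\kappa|v|_++|w-v|_+ .
\]
Because $k(t)=z+O(1/z)$, the function $P_+v(t)$ runs through all polynomials as $F$ varies. Letting it tend to $P_+w(t)$ gives $|w(t)|_-\le\kappa|w(t)|_+$. As $Q(w(t))=0$, it follows that $w(t)$ is constant in $\theta$. By the equation, $w$ is also constant in $t$. Finally $P_+w(1)=0$, so $w=0$.
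\end{proof}

\begin{thm}\label{thm:exp}
Every $X\in\cP$ has a unique normalized solution $h$. The curves $h(t)$ are nested and extend to $e^{C\ell(X)}$-qc maps. Set $\Exp(X):=(h(0),h(1))\in\qAnn$. Then:
\begin{enumerate}
\item[(i)] $K(\Exp X)\le e^{C\ell(X)}$.
\item[(ii)] $(h(s),h(t))$ represents $\Exp(X|_{[s,t]})$. Thus $\Exp$ takes concatenation to gluing.
\item[(iii)] If $X_n\to X$ in $\cP$, then $h_n\to h$ uniformly.
\item[(iv)] If $X$ varies in a holomorphic family, then so does $h\in C(S^1\times[0,1])$.
\item[(v)] If $X$ is real, then $\Exp(X)\in\QS$ is the time one map of the equation $\dot\theta=X(\theta,t)$.
\end{enumerate}
\end{thm}

\begin{proof}
Lemmas~\ref{lem:compact} and~\ref{lem:unique} give existence, uniqueness and (i). They also give (iii) when the $X_n$ are elliptic, and the general case of (iii) follows by a diagonal argument.

For (ii), approximate $X$ by elliptic paths. The $h_n^{s,t}$ converge to the normalized solution on $[s,t]$. Lemma~\ref{lem:K} gives uniformly qc equivalences from their end curves to $(h_n(s),h_n(t))$. By (Q1), these subconverge to a qc map, which is holomorphic in the limiting bulk.

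For (iv), the mollified paths form holomorphic families $X_{n,p}$ of elliptic paths. Fix $p_0$. Then $h_{n,p}=W_p\circ h_{n,p_0}$, where $W_p=z+O(1/z)$ solves a Beltrami equation whose coefficient is supported on the annulus and is holomorphic in $p$. So $h_{n,p}$ is holomorphic in $p$. These functions are bounded by $2$, so their limit is holomorphic too.

For (v), first let $X$ be smooth, with flow $\varphi_t$. Choose $\gamma$ so that $(\gamma,\gamma\circ\varphi_1^{-1})$ is the normal form of $\varphi_1$. Then $h(t)=\gamma\circ\varphi_t^{-1}$ is the normalized solution, and $h(1)\circ\varphi_1=h(0)$. For general $X$, mollify without adding $i/n$. The flows converge uniformly by Osgood's uniqueness theorem, so the last identity persists by (iii).
\end{proof}

We close the section by comparing with the smooth theory. The following fact is not used later.

\begin{prop}\label{prop:smooth}
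If $X\in\cP$ is smooth, then $h$ is smooth and each $h(t)$ is a smooth embedding.
\end{prop}

\begin{proof}
Write $X=a+ib$. For smooth $v=P_\pm v$ we claim that
\[
\pm\Re\langle Xv_\theta,v\rangle_{H^m}\le C_m\|v\|_{H^m}^2 .
\]
Commuting with $\partial_\theta^m$ reduces this to $m=0$. The term involving $a$ is bounded by integration by parts. The term involving $b$ is $-\Re\langle b|D|v,v\rangle$, where $|D|$ is the multiplier $|n|$. Now $\Re\langle b|D|v,v\rangle$ differs from $\langle b|D|^{1/2}v,|D|^{1/2}v\rangle\ge0$ by a bounded form, with matrix $\frac12\hat b(j-k)(\sqrt{|j|}-\sqrt{|k|})^2$. This proves the claim, with constants that are uniform for the paths $X+i/n$.

Let $u=h_n^{s,t}$ be the solution for $X+i/n$. The operators $P_\pm X\partial_\theta P_\mp$ are smoothing, and $|u|\le2$. Apply Gr\"onwall's inequality forward from $s$ to $P_-u$, and backward from $t$ to $P_+u$. This bounds all Sobolev norms of $u$, uniformly in $n,s,t$. So the normalized solutions for $X$ are smooth. When $t-s$ is small, the equation and the normalization show that they are $C^1$-close to $e^{i\theta}$, and hence $\Exp(X|_{[s,t]})\in\Ann$. By Theorem~\ref{thm:exp}(ii), this holds for all $s\le t$. Thus $h(t)$ is the middle curve in a product of two smooth annuli, and is a smooth embedding.
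\end{proof}

\section{Polar decomposition}\label{sec:polar}

Let $A=(\gamma_0,\gamma_1)$, let $\Gamma_j$ be the image of $\gamma_j$, and let $T=\Gamma_0\cap\Gamma_1$. We first attach to $A$ a flow and a homeomorphism of the circle.

Suppose that $T\ne\emptyset$. A component $J$ of $\Gamma_1\setminus T$ is a crosscut of the disc $\Ext\gamma_0\cup\{\infty\}$. The side of $J$ that does not contain $\Ext\gamma_1$ is a simply connected component $B$ of the bulk. It is bounded by $\bar J$ and by a component $I$ of $\Gamma_0\setminus T$ with the same endpoints. (The endpoints coincide if $T$ is a point.) All components of the bulk and of $\Gamma_0\setminus T$ arise in this way. Let
\[
\Sigma=\{-1\le\Im w\le0\}.
\]
There is a homeomorphism $\sigma:\Sigma\to I\cup B\cup J$, conformal in the interior, with $\sigma(\R)=I$ and $\sigma(\R-i)=J$. It is unique up to real translations. If $T=\emptyset$, we instead let $\sigma$ be the conformal universal covering of the closed annulus by $\Sigma$, with $\sigma(\R)=\Gamma_0$.

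For $z\in\Gamma_0$ and $s\in\Sigma$, define
\begin{equation}\label{eq:H}
H(z,s)=\begin{cases}\sigma(x+s)&\text{if }z=\sigma(x),\ x\in\R,\\ z&\text{if }z\in T.\end{cases}
\end{equation}
The following bijections of $S^1$ depend only on the class of $A$:
\[
\tau^A_s=\gamma_0^{-1}\circ H(\cdot,s)\circ\gamma_0\quad(s\in\R),\qquad
\psi^A=\gamma_1^{-1}\circ H(\cdot,-i)\circ\gamma_0 .
\]
We will show that $\psi^A\in\QS$, that $\tau^A$ is a positive flow, and that $A=\psi^A\tau^A_i$.

Let $b\ge0$ be a Lipschitz function with zero set $N$. On each component of $S^1\setminus N$, the function $x=\int d\theta/b$ is a coordinate with range $\R$. If $N$ is empty, it is a coordinate on the universal cover.

\begin{lem}\label{lem:strip}
A continuous function $h$ on $S^1\times[0,1]$, bounded in $H^{1/2}$, is a solution for the constant path $ib$ if and only if it is holomorphic in $x-it$ for $\theta\notin N$, $0<t<1$, and independent of $t$ for $\theta\in N$.
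\end{lem}

\begin{proof}
The equation says that
\begin{equation}\label{eq:weak}
\iint h\,\big(\phi_t+i(b\phi)_\theta\big)\,d\theta\,dt=0
\end{equation}
for all Lipschitz $\phi$ with compact support in $0<t<1$. Off $N$, the substitution $\phi=\tilde\phi/b$ turns this into the weak Cauchy--Riemann equation in the variable $x-it$.

Suppose that \eqref{eq:weak} holds, and let $\theta_0\in N$. Take $\phi=\alpha(t)\rho_\varepsilon(\theta-\theta_0)$, where $\rho_\varepsilon$ is a mollifier. The functions $(b\rho_\varepsilon)_\theta$ are bounded in $L^1$, have integral zero, and concentrate at $\theta_0$. In the limit we get $\int h(\theta_0,t)\alpha'(t)\,dt=0$, so $h(\theta_0,\cdot)$ is constant.

Conversely, suppose that $h$ has the two stated properties. Let $\chi_\varepsilon(\theta)$ be a cutoff equal to $0$ where $\dist(\theta,N)\le\varepsilon$ and to $1$ where $\dist(\theta,N)\ge2\varepsilon$, with $|\chi_\varepsilon'|\le1/\varepsilon$. Then \eqref{eq:weak} holds for $\chi_\varepsilon\phi$. The functions $b\chi_\varepsilon'$ are bounded and tend to zero pointwise. So the part of the integral \eqref{eq:weak} over $S^1\setminus N$ vanishes. The part over $N$ also vanishes, since there $h$ is independent of $t$ and $(b\phi)_\theta=0$ almost everywhere.
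\end{proof}

\begin{prop}\label{prop:KAK}
Every $A\in\qAnn$ can be written as $\psi\Exp(ib)\varphi$, with $\varphi,\psi\in\QS$ and $b\ge0$ Lipschitz.
\end{prop}

\begin{proof}
By (Q2), we may choose a representative with $\Gamma_0=S^1$. Put $h(t)=H(\cdot,-it)$. We first show that these curves extend to uniformly qc maps.

Schwarz reflection in $S^1$ extends each $\sigma$ to the strip $|\Im w|<1$. The extension is univalent, or a covering of a ring domain if $T=\emptyset$. The images of the different extensions are disjoint from each other and from $T$. So \eqref{eq:H} defines a function on $S^1\times\{|\Im s|<1\}$ that satisfies the hypotheses of (Q4). This treats $0\le t\le1/2$.

For $t\ge1/2$ we reflect in the other boundary curve. Let $R$ be a qc map that takes $\Int\gamma_1$ conformally onto $\D$, with $R(0)=0$. Each $R\circ\sigma$ omits $0$, and so extends by reflection to a holomorphic map on $-2<\Im w<0$. Apply (Q4) to the motion
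\[
(R\circ\sigma)(x-i)\mapsto(R\circ\sigma)(x-i+s)
\]
of $S^1$ that fixes $R(T)$. Let $k_t$ be the map on $\Gamma_1$ that fixes $T$ and sends $\sigma(x-i)$ to $\sigma(x-it)$. It follows that the $k_t$, for $1/2\le t\le1$, extend to uniformly qc maps. Hence so do the curves
\[
h(t)=k_t\circ k_{1/2}^{-1}\circ h(1/2).
\]
By (Q1), the $h(t)$ are equicontinuous. They are pointwise continuous in $t$, so $h$ is jointly continuous.

Next we define $b$. Write $\sigma(x)=e^{i\vartheta(x)}$ for real $x$. Set $b(\vartheta(x))=\vartheta'(x)>0$, and set $b=0$ on $T$. If $T=\emptyset$, then $b$ is real analytic. Otherwise $\sigma$ is univalent on the unit disc about $x$ and omits $T$. Bieberbach's inequality and Koebe's theorem then give
\[
|b'|=\big|\Re(\sigma''/\sigma')\big|\le4,\qquad b=|\sigma'|\le4\dist(\sigma(x),T).
\]
So $b$ is Lipschitz, and $x=\int d\theta/b$.

Let $\Phi$ be an equivalence that puts $(h(0),h(1))$ in normal form. Then $\Phi\circ h$ is bounded in $H^{1/2}$ by \eqref{eq:dirichlet}, and it has the two properties in Lemma~\ref{lem:strip}. By uniqueness of normalized solutions, $(h(0),h(1))=\Exp(ib)$. The curves $h(0)$ and $h(1)$ are quasisymmetric parametrizations of $\Gamma_0$ and $\Gamma_1$, so \eqref{eq:reparam} completes the proof.
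\end{proof}

\begin{lem}\label{lem:intrinsic}
If $A=\psi\Exp(ib)\varphi$ with $b\ge0$ Lipschitz, then $\psi^A=\psi\varphi$ and $\tau_s^A=\varphi^{-1}\exp(sb\partial_\theta)\varphi$.
\end{lem}

\begin{proof}
By \eqref{eq:reparam} we may assume that $\varphi=\psi=\id$. Let $h$ be the normalized solution for $ib$, and suppose first that $N\neq\emptyset$. By Lemma~\ref{lem:strip}, $h(0)$ maps $N$ into $T$, and over each component of $S^1\setminus N$ the function $h$ is a non-constant holomorphic function of $w=x-it\in\mathring\Sigma$.

This function is open and takes values in the closed annulus, so it takes values in the bulk. It tends to $\Gamma_0$ and $\Gamma_1$ on the two sides of $\Sigma$, and to points of $T$ at the two ends. It is therefore a proper map onto a component $B$ of the bulk. A point of the side $I$ of $B$ has at most one preimage on the boundary, because $h(0)$ is injective. So the degree is one, and the map is one of the maps $\sigma$. It follows that
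\[
H(h(\theta,0),s)=h\big(\exp(sb\partial_\theta)\theta,\,0\big)\quad(s\in\R),\qquad H(h(\theta,0),-i)=h(\theta,1),
\]
which is the assertion. If $N=\emptyset$, the same argument applies to the quotient of $\Sigma$ by the period of $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
We first check that $\tau_i$ depends only on $\tau$. Suppose that $\chi\in\QS$ satisfies $\chi\circ\exp(s\tilde b\partial_\theta)=\exp(sb\partial_\theta)\circ\chi$, and let $h$ be the normalized solution for $ib$. The map $\chi$ matches the two zero sets, and it matches the coordinates $x$ up to translation. By Lemma~\ref{lem:strip}, the curves $h(t)\circ\chi$, followed by a normalizing equivalence, form the normalized solution for $i\tilde b$. So $\Exp(i\tilde b)=\chi^{-1}\Exp(ib)\chi$, as required.

The decomposition $A=\psi\tau_i$ exists by Proposition~\ref{prop:KAK}. It is unique because Lemma~\ref{lem:intrinsic} gives $\psi=\psi^A$ and $\tau=\tau^A$.

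Finally, every element of $\QS$ is the time one map of a bounded path of real Zygmund fields \cite{Rei,GL}. Indeed, let $\mu$ be the Beltrami coefficient of an extension that is symmetric in $S^1$. The normalized solutions for $t\mu$ preserve $S^1$. Their velocity fields have bounded $\bar\partial$-derivative, and so are uniformly Zygmund. It remains to append a path of M\"obius maps. Surjectivity of $\Exp$ now follows from Proposition~\ref{prop:KAK} and parts (ii) and (v) of Theorem~\ref{thm:exp}.
\end{proof}

\section{Universality of the central extension}\label{sec:universal}

In this section all annuli are smooth. Let $\cX$ be the Lie algebra of smooth complex vector fields on $S^1$, with bracket $[X,Y]=X_\theta Y-XY_\theta$, and let $L_n=z^{n+1}\partial_z$. Let $\omega$ be the Virasoro cocycle,
\[
\omega(L_m,L_n)=\tfrac1{12}(m^3-m)\delta_{m+n,0}.
\]

We recall the description of $\tAnn$ from \cite[\S5]{HT24} and \cite[\S2]{HT25}. A \emph{framing} of an annulus is a smooth nested family of embeddings $h(t)$ running from its inner curve to its outer curve. Every annulus has one. For a homotopy $h(\theta,t;u)$ of framings, put $X=-h_t/h_\theta$ and $Y=-h_u/h_\theta$. Then $Y=0$ at $t=0,1$, and by \cite[Lem.~5.4]{HT25},
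\begin{equation}\label{eq:flat}
Y_t-X_u=[X,Y].
\end{equation}
The semigroup $\tAnn$ consists of classes $[A,h,z]$, with $z\in\C$, subject to the relation
\begin{equation}\label{eq:rel}
[A,h_0,z]=\Big[A,\ h_1,\ z+\iint\omega(X,Y)\,dt\,du\Big]
\end{equation}
for every homotopy from $h_0$ to $h_1$. The product concatenates the framings and adds the scalars.

The thick annuli form an ideal $\Ann^\circ\subset\Ann$. Normal forms make it a connected complex Fr\'echet manifold with holomorphic multiplication.

\begin{defn}
Let $Z$ be a finite-dimensional abelian Lie group, not necessarily connected. A \emph{central extension} of $\Ann$ by $Z$ is a surjective homomorphism of semigroups $E\to\Ann$, together with an action of $Z$ that is simply transitive on the fibres and satisfies $z(ee')=(ze)e'=e(ze')$. It is \emph{smooth} if the preimage $E^\circ$ of $\Ann^\circ$ is a smooth principal $Z$-bundle with smooth multiplication. Holomorphic extensions are defined in the same way.
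\end{defn}

No regularity is required over annuli that are not thick. We begin with the statement that will give uniqueness.

\begin{lem}\label{lem:perfect}
Every homomorphism $\chi$ from $\tAnn$ to an abelian group is trivial.
\end{lem}

\begin{proof}
For $n=1,2$, let $\mathfrak s_n$ be the span of $L_{-n},L_0,L_n$. On this subalgebra $\omega=\nu_n([\cdot,\cdot])$, where $\nu_n(L_{\pm n})=0$ and $\nu_n(L_0)=(n^2-1)/24$. For a framing whose path $X$ lies in $\mathfrak s_n$, put
\[
e_n(h)=\Big[A,\ h,\ -\int\nu_n(X)\,dt\Big].
\]
This is multiplicative. By \eqref{eq:flat} and \eqref{eq:rel}, it is invariant under homotopies with $X,Y\in\mathfrak s_n$.

Let $m_t$ be a path of M\"obius maps with $m_t(\D)$ increasing. After composing with a fixed M\"obius map, we may assume that these discs are bounded and contain $0$. Then $h=m_t(e^{in\theta})^{1/n}$ is a framing whose path lies in $\mathfrak s_n$. Put $\chi_n(m)=\chi(e_n(h))$. This does not depend on the fixed M\"obius map. It is additive, and invariant under homotopies through increasing paths. It vanishes on paths in $\Aut(\D)$, since the universal cover of that group is perfect.

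Let $R_a$ be the path $z\mapsto e^{at}z$. Suppose that the end circles of $m$ are M\"obius equivalent to $|z|=1$ and $|z|=e^a$. We claim that $\chi_n(m)=\chi_n(R_a)$. Move the circles to that position, and write $m_t=c_t+\rho_tg_t$ with $g_t\in\Aut(\D)$. The discs increase exactly when $|\dot c|\le\dot\rho$. So we may scale $c_t$ down to zero. We may then deform the path to $R_a$, preceded and followed by paths in $\Aut(\D)$. This proves the claim.

Now concatenate $R_a$, a path in $\Aut(\D)$, and $R_a$. The modulus of the result takes every value in $[2a,\infty)$ as the middle path varies. Taking the value $3a$ gives $2\chi_n(R_a)=\chi_n(R_{3a})=3\chi_n(R_a)$, so $\chi_n(R_a)=0$.

Thus $\chi$ kills both $e_1(h)$ and $e_2(h)$ for the framing $h=e^{i(\theta-\zeta t)}$, whenever $\zeta\in\R$ or $\zeta\in i\R_{>0}$. These two elements differ by the scalar $i\zeta/8$. So $\chi$ kills the central $\C$. Taking $\zeta=2\pi$ shows that it kills the central $\Z$. It therefore descends to $\Ann$, where it kills the round annuli. It also kills $\Diff(S^1)$, which is perfect \cite{Thu}. By uniformization it kills $\Ann^\circ$, and since this is an ideal, $\chi$ is trivial.
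\end{proof}

\begin{lem}\label{lem:constant}
Let $F$ be a continuous map from $\Ann^\circ$ to a Hausdorff space. If $F(AB)=F(A)$ for all thick $A$ and $B$, then $F$ is constant.
\end{lem}

\begin{proof}
Let $D_a$ be the round annulus of modulus $a$. Then $D_aA\to A$ as $a\to0$. Hence $F(A)=\lim F(D_aA)=\lim F(D_a)$.
\end{proof}

Fix a smooth central extension $E$, and let $\mathfrak z$ be the Lie algebra of $Z$. Since $E^\circ$ has no unit, we recover its Lie algebra from invariant vector fields. For $X\in\cX$, let $\xi_X$ be the vector field on $\Ann^\circ$ that varies the outer curve by $\delta\gamma_1=-X\gamma_1'$. Let $\eta_X$ be the one that varies the inner curve by $\delta\gamma_0=X\gamma_0'$. Denoting the derivatives of left and right multiplication by dots, we have
\begin{equation}\label{eq:fields}
[\xi_X,\xi_Y]=-\xi_{[X,Y]},\qquad\xi_X(AB)=\xi_X(A)\cdot B,\qquad D\cdot\xi_X(A)=\eta_X(D)\cdot A .
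\end{equation}
The first two identities are direct computations on pairs of curves. The third says that moving the common curve of $D$ and $A$ does not change $DA$.

\begin{lem}\label{lem:lifts}
There are $Z$-invariant lifts $\hat X$ of the fields $\xi_X$ to $E^\circ$, real linear in $X$ and jointly smooth, and a real linear map $\lambda:\C\to\mathfrak z$, such that
\begin{equation}\label{eq:lifts}
\hat X(ab)=\hat X(a)\cdot b,\qquad[\hat X,\hat Y]+\widehat{[X,Y]}=\lambda(\omega(X,Y)).
\end{equation}
If $E$ is holomorphic, these data may be chosen complex linear and holomorphic.
\end{lem}

\begin{proof}
Fix $d\in E^\circ$ over $D$, and a continuous linear lift $\hat\eta_X\in T_dE^\circ$ of $\eta_X(D)$. Left multiplication by $d$ is $Z$-equivariant, so it is an isomorphism on vertical tangent spaces. By \eqref{eq:fields}, there is a unique lift $\hat X(a)$ of $\xi_X$ with
\[
d\cdot\hat X(a)=\hat\eta_X\cdot a .
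\]
It is smooth, linear in $X$, and $Z$-invariant. Associativity gives $\hat X(ab)=\hat X(a)\cdot b$.

The field $\kappa(X,Y)=[\hat X,\hat Y]+\widehat{[X,Y]}$ is vertical and $Z$-invariant, so it is a function $\Ann^\circ\to\mathfrak z$. It is invariant under right multiplication, and hence constant by Lemma~\ref{lem:constant}. By the Jacobi identity, $\kappa$ is a continuous $2$-cocycle on the real Lie algebra $\cX$.

The complexification of this Lie algebra is $\cX\oplus\overline{\cX}$. Both summands are perfect, so a cocycle has no mixed terms. The continuous second cohomology of the complex Lie algebra $\cX$ is spanned by $\omega$ \cite{GF}. It follows that $\kappa=\lambda\circ\omega+\nu([\cdot,\cdot])$, for continuous real linear maps $\lambda$ and $\nu$. Replacing $\hat X$ by $\hat X-\nu(X)$ gives \eqref{eq:lifts}. In the holomorphic case, choose $\hat\eta$ complex linear. Then $\kappa$ is complex bilinear, and $\lambda$ and $\nu$ are complex linear.
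\end{proof}

\begin{thm}\label{thm:universal}
For every smooth central extension $E$ of $\Ann$, there is a unique homomorphism of semigroups $\tAnn\to E$ over $\Ann$. It is smooth over $\Ann^\circ$, and it is holomorphic there if $E$ is.
\end{thm}

\begin{proof}
Two such homomorphisms differ by a homomorphism $\tAnn\to Z$, so uniqueness follows from Lemma~\ref{lem:perfect}.

Let $h$ be a framing of $B\in\Ann$, with path $X$, and let $a\in E^\circ$ lie over $A$. The curve $A_t=(h(0),h(t))\,A$ in $\Ann^\circ$ has velocity $\xi_{X(t)}$. Lift it to an integral curve of $\hat X(t)$ starting at $a$. The lift exists and is unique, since in a local trivialization it is given by an ordinary integral in $\mathfrak z$. Denote its endpoint by $T_h(a)$. The map $T_h$ is smooth, and it commutes with $Z$ and with right multiplication.

Choose $e\in E$ over $B$. The map $a\mapsto ea$ is smooth. Indeed, it covers a smooth map of $\Ann^\circ$, and $d(ea)=(de)a$ is smooth in $a$ for fixed $d\in E^\circ$. So $T_h(a)=z(A)\,ea$ for a smooth function $z:\Ann^\circ\to Z$. This function is invariant under right multiplication, and hence constant by Lemma~\ref{lem:constant}. There is therefore a unique $e(h)\in E$ over $B$ such that
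\[
T_h(a)=e(h)\,a\qquad\text{for all }a\in E^\circ .
\]
It is unchanged by reparametrizing time, and it takes concatenations to products.

Now let $h(\theta,t;u)$ be a homotopy of framings, and pull $E^\circ$ back along the resulting map $(t,u)\mapsto A_{t,u}$. The fields $\partial_t+\hat X$ and $\partial_u+\hat Y$ define a connection on this bundle over the square. By \eqref{eq:flat} and \eqref{eq:lifts}, their bracket is
\[
\widehat{Y_t}-\widehat{X_u}+[\hat X,\hat Y]=\lambda(\omega(X,Y)).
\]
Since $Y$ vanishes at $t=0$ and $t=1$, Stokes' theorem gives
\[
e(h_1)=\exp\Big(-\lambda\iint\omega(X,Y)\,dt\,du\Big)\,e(h_0).
\]
Comparing with \eqref{eq:rel}, we see that
\[
[B,h,z]\longmapsto\exp(\lambda(z))\,e(h)
\]
is a well-defined homomorphism $\tAnn\to E$.

Over $\Ann^\circ$, the local trivializations of $\tAnn$ are given by families of framings. The element $e(h)d=T_h(d)$ is computed by integrals that depend smoothly on the framing, and that depend holomorphically on it when $E$ is holomorphic. So the same is true of $e(h)$.
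\end{proof}

In particular, let $\pi$ be a projective representation of $\Ann$ whose associated $\C^\times$-extension is holomorphic. Then $\pi$ lifts uniquely to a linear representation of $\tAnn$, in which $z\in\C$ acts by $e^{cz}$ for a well-defined central charge $c\in\C$.

\end{document}
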